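# Learning Mixtures of Markov Random Fields in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Markov random fields describe dependent variables through a graph of local interactions, and a single field of bounded degree can be learned efficiently at any temperature. Data pooled from several unlabeled populations follow a mixture of such fields, which in general has no local Markov structure. Existing guarantees for these mixtures require rank or genericity conditions, restrictions on the labels, or graphs without edges. We remove these requirements. For fixed $k$, every mixture of $k$ fields with bounded degrees and bounded coefficients, on unknown and possibly different graphs with $n$ nodes, can be learned to total variation distance $\varepsilon$ with $\mathrm{poly}(n/\varepsilon)$ samples and time. The output is a mixture of the same kind. No separation, minimum weight or correlation decay is assumed. If the weights are bounded below and every two components differ at a sufficiently large constant number of nodes, then $O(\log n)$ samples suffice to recover the coefficients of all $k$ components. The method conditions on a few nodes to build a signed reweighting of the data that isolates one component, and then maximizes the reweighted pseudo-likelihood. We give applications to Ising models, trees, Bayesian networks and networks with hidden hubs.

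## 1. Introduction

Markov random fields (Besag, 1974) model a large collection of variables that interact along the edges of a network. They include the Ising and Potts models and are a standard tool in spatial statistics, image analysis and genomics. Let $\mathcal X=\{0,\dots,q-1\}$. A field of order $r$ on the nodes $[n]$ is a distribution on $\mathcal X^n$ of the form
$$P_\theta(x)\propto e^{H_\theta(x)},\qquad H_\theta(x)=\sum_{S,z}\theta_{S,z}\,\mathbf 1\{x_S=z\},\tag{1.1}$$
where $S$ ranges over nonempty sets of at most $r$ nodes and $z$ over $\{1,\dots,q-1\}^S$. The graph $G_\theta$ joins two nodes if both lie in a set $S$ that carries a nonzero coefficient. The normalizing constant in (1.1) is intractable, but the conditional distribution
$$\pi_i^\theta(s\mid x)=P_\theta\big(X_i=s\mid X_j=x_j\text{ for all }j\ne i\big)$$
involves only the neighbors of $i$. For this reason a field of bounded degree can be learned in polynomial time even when it has long-range correlations (Abbeel et al., 2006; Bresler et al., 2013).

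These guarantees require all observations to come from one field. Often they come from several unlabeled populations, such as cell types or disease subtypes, each with its own network. Their law is then
$$p=\sum_{a=1}^k w_aP_{\theta_a},\qquad w_a\ge0,\quad \sum_{a=1}^k w_a=1.\tag{1.2}$$
Under $p$, each variable depends on all the others through the posterior probability of the label, so neighborhood regression no longer applies. Such mixtures are usually fitted by the EM algorithm (Meilă and Jordan, 2000), without global guarantees. This raises the following question.

> For fixed $k$, can every mixture of $k$ Markov random fields with bounded degrees and coefficients be learned in polynomial time?

The corresponding question has a positive answer for product distributions (Feldman et al., 2008) and for Gaussians (Belkin and Sinha, 2010; Moitra and Valiant, 2010). To our knowledge it has remained open for (1.2), even for two Ising models. There are two obstacles. First, the moments of (1.1) are not tractable functions of $\theta$. Second, approximate counting and sampling are NP-hard at low temperature (Sly and Sun, 2014). Even with a short list of candidate mixtures in hand, one therefore cannot choose among them by likelihood or by the usual pairwise tests.

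In this paper we answer the question affirmatively. Our starting point is the approach of Mukherjee et al. (2021) to logistic regression under network dependence. They avoid the normalizing constant by using the pseudo-likelihood (Besag, 1975). They handle low temperatures by conditioning on part of the network so that the rest becomes weakly dependent, a device due to Dagan et al. (2021). We use conditioning in the same spirit to make *products* of pseudo-likelihood scores factorize. The score
$$\chi^{\theta}_{i,s}(x)=\mathbf 1\{x_i=s\}-\pi^\theta_i(s\mid x)\tag{1.3}$$
has mean zero under $P_\theta$ given the other coordinates. Choose a few nonadjacent nodes, called *anchors*, and condition on their neighbors. Within every component, the anchors become independent of each other and of the rest of the network. Multiplying the data by one score at each anchor then cancels one component per anchor, and each score depends on a single unknown number. We maximize the pseudo-likelihood of the data under these signed weights, and call the result the *filtered pseudo-likelihood* estimate.

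Two further arguments are needed when the components are arbitrary. An extremal choice of anchors ensures that every component is either cancelled or nearly identical to the target away from a bounded set of nodes, and that the surviving weights all have one sign. A local-to-global inequality then lets us validate the estimates without simulating from them. Together these give a polynomial-time estimate of $p$ (Theorem 2.2) and show that a mixture is stably determined by its marginals of bounded order (Theorem 2.4). Under a mild separation condition, we also recover the individual components from $O(\log n)$ samples (Theorem 2.6).

### 1.1. Related Work

For a single field, faster algorithms were given by Bresler (2015), Vuffray et al. (2016) and Klivans and Meka (2017). Daskalakis et al. (2025) study the total variation error of the pseudo-likelihood estimate.

The closest work on mixtures is that of Anandkumar et al. (2012), who condition on separators to reduce to mixtures of product distributions. Their guarantees require rank conditions, an alphabet larger than $k$ (or a grouping of nodes), and a node that is isolated in every component. Under those conditions they allow $k$ to grow. Gordon et al. (2021) condition on Markov boundaries to identify nondegenerate mixtures of Bayesian networks on a known common graph. Mazaheri et al. (2023) recover an unknown common graph, up to Markov equivalence, for generic parameters. Our isolation of anchors is related to all three reductions, and to the coding method of Besag (1974).

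Recently, Sood and Shah (2026) treated two pairwise fields with a shared interaction matrix, which may be dense. They require the label sequence to lie in a known set of subexponential size. This excludes the independent labels of (1.2).

Three other ideas have influenced the proofs. Guessing a few extremally chosen parameters, solving for the rest and selecting from the resulting list is the strategy of Feldman et al. (2008); see also Chen and Moitra (2019). Test functions that isolate one component were used for Mallows mixtures by Liu and Moitra (2018). Lemma C.1 is a discrete analogue of Turán's inequality for exponential sums (see Nazarov, 1993).

### 1.2. Notation

Throughout, $k,q\ge2$, $d\ge1$, $2\le r\le d+1$ and $\lambda>0$ are fixed and known, and $n\ge 2$. The letters $c,C$ denote positive constants that depend only on $k,q,d,r,\lambda$ and may change between lines. Constants in exponents $O(\cdot)$ are absolute. Put
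$$D=2kd,\qquad L=2k(D^2+1),\qquad \nu=\sum_{j=0}^{r-1}\binom dj(q-1)^{j+1}.$$
At most $\nu$ nonzero coefficients involve any node of degree at most $d$.

For $z\in\mathcal X^W$, let $x^z$ be $x$ with its coordinates in $W$ replaced by $z$. For a single node we write $x^{i\to s}$. The set of neighbors of $i$ is $\partial i$. For a signed measure $f$, let $\langle f,\psi\rangle=\sum_xf(x)\psi(x)$ and let $f_W$ be the marginal of $f$ on $W$. Define
$$\|f\|_{(j)}=\max_{|W|\le j}\|f_W\|_1 .$$
This is the maximum of $|\langle f,\psi\rangle|$ over functions $|\psi|\le1$ of at most $j$ nodes. Finally,
$$\Delta_i(\theta,\theta')=\max_{s,x}\big|\pi_i^\theta(s\mid x)-\pi_i^{\theta'}(s\mid x)\big|.$$

### 1.3. Organization

Section 2 states the main results, and Section 3 specializes them to common network models. Section 4 describes the algorithm. The proofs are in the Appendix.

## 2. Rates of Consistency

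We observe $N$ independent samples from (1.2), with empirical distribution $\hat p$. Section 2.1 concerns estimation of $p$, and Section 2.2 concerns estimation of its components.

### 2.1. Estimation of the Mixture

Our first result needs only one assumption.

**Assumption 2.1.** Each $\theta_a$ belongs to the set $\Theta$ of parameters $\theta$ such that $\|\theta\|_\infty\le\lambda$ and $G_\theta$ has maximum degree at most $d$.

The bound $\lambda$ is arbitrary, so the components may be at low temperature.

**Theorem 2.2.** *Suppose Assumption 2.1 holds, let $\varepsilon,\rho\in(0,1/2)$, and let*
$$N\ge C\,\big(n^{4k-2}/\varepsilon\big)^{2k+2}\log(n/\rho).$$
*With probability at least $1-\rho$, Algorithm 1 with Step 4(a) returns $\hat\theta_1,\dots,\hat\theta_k\in\Theta$ and a probability vector $\hat w$ such that*
$$\mathrm{TV}\Big(p,\ \sum_{a=1}^k\hat w_aP_{\hat\theta_a}\Big)\le\varepsilon .$$
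*The running time is at most $CN(n/\varepsilon)^{O(k^4d\nu)}$.*

The components may be arbitrarily close, the weights may be arbitrarily small, and the representation (1.2) need not be unique.

**Remark 2.3.** We have not optimized the exponents, but some dependence on $r$ and $k$ is to be expected. A single field of order $r$ can encode a noisy parity of $r-1$ variables (Klivans and Meka, 2017). For mixtures of product distributions, Chen and Moitra (2019) prove a statistical query lower bound whose exponent grows with $k$.

The proof of Theorem 2.2 is in Appendix A and has three steps.

- *Existence of a filter.* For every component there is a choice of anchors that cancels all substantially different components and leaves weights of one sign (Lemma A.1).
- *Consistency of the filtered pseudo-likelihood.* For this choice, the filtered objective has a small gradient at the target and positive curvature, which gives an accurate estimate (Lemma A.2).
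- *Validation.* Any filter that passes a local score test, whether or not it was chosen correctly, reveals the low-order marginals of its own fitted field (Lemma A.3).

We can therefore compare the low-order marginals of a candidate mixture with those of the data. The next result, proved in Appendix C, shows that this comparison is enough.

**Theorem 2.4.** *If $p$ and $p'$ are two mixtures of the form (1.2) that satisfy Assumption 2.1, then*
$$\mathrm{TV}(p,p')\le Cn^{2k-1}\max_{|W|\le L}\mathrm{TV}(p_W,p'_W).$$

The bound is linear in the local discrepancy and does not deteriorate as components merge.

### 2.2. Estimation of the Components

The components are not always identifiable. For instance, a mixture of two product distributions that differ at one node is again a product distribution. It suffices that they differ at a constant number of nodes.

**Assumption 2.5.** For known $w_0,\gamma\in(0,1)$, all weights are at least $w_0$, and for all $a\ne b$ there are at least $2L$ nodes $i$ with $\Delta_i(\theta_a,\theta_b)\ge\gamma$.

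The distinguishing nodes are unknown and may depend on the pair. The components may still overlap so much that individual samples cannot be classified.

**Theorem 2.6.** *Suppose Assumptions 2.1 and 2.5 hold, let $\eta,\rho\in(0,1/2)$, and let*
$$N\ge \frac{C\log(n/\rho)}{w_0^{4}\,\gamma^{8(k-1)}\,\eta^{2}}.$$
*With probability at least $1-\rho$, Algorithm 1 with Step 4(b) returns estimates that satisfy, after relabeling,*
$$\|\hat\theta_a-\theta_a\|_\infty\le\eta\quad\text{and}\quad|\hat w_a-w_a|\le\eta\qquad\text{for all }a.$$
*The running time is at most $CN\big(n/(w_0\gamma\eta)\big)^{O(k^4d\nu)}$.*

The proof is in Appendix B.

**Remark 2.7.** For fixed $w_0$ and $\gamma$, the rate is $\sqrt{\log n/N}$, as for a single field. If all nonzero coefficients have magnitude at least $\alpha$, taking $\eta<\alpha/2$ and thresholding at $\alpha/2$ recovers all $k$ graphs exactly.

## 3. Application to Various Network Models

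### 3.1. Ising Models on Bounded Degree Graphs

Consider an Ising model on $\{-1,1\}^n$ with maximum degree $d$, whose couplings and external fields are bounded by $M$. In $\{0,1\}$ coordinates it lies in $\Theta$ with $q=r=2$, $\lambda=2(d+1)M$ and $\nu=d+1$. Theorem 2.2 gives the following.

**Corollary 3.1.** *For every fixed $M$, a mixture of $k$ such Ising models can be learned to total variation distance $\varepsilon$, with probability at least $0.99$, in time $C(n/\varepsilon)^{O(k^4d^2)}$. The output is a mixture of $k$ Ising models of maximum degree $d$.*

This covers ferromagnets, antiferromagnets and diluted spin glasses on both sides of their phase transitions.

### 3.2. Trees and Bayesian Networks

Suppose each component is a Bayesian network on its own unknown graph, with total degree at most $d_0$ and all conditional probabilities at least $\alpha>0$. Its log-density is a sum of terms bounded by $\log(1/\alpha)$, each involving one node and its parents. Each node appears in at most $d_0+1$ terms. Expanding the terms by Möbius inversion verifies Assumption 2.1 with
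$$d=d_0^2,\qquad r=d_0+1,\qquad \lambda=(d_0+1)2^{d_0+1}\log(1/\alpha).$$
Hence these mixtures, including mixtures of trees of bounded degree, can be learned in polynomial time without faithfulness or genericity. The estimate is a mixture of $k$ undirected fields.

### 3.3. Networks with Hidden Hubs

Consider an Ising model with bounded couplings and external fields in which $h$ nodes are unobserved. The hidden nodes may have arbitrary degree, while the observed nodes induce a graph of maximum degree $d$. Conditioning on the hidden spins changes each observed external field by a bounded amount. The observed law is therefore a mixture with $k=2^h$ that satisfies Assumption 2.1, and it can be learned in polynomial time for every fixed $h$.

## 4. Computation of the Estimates

The algorithm has two tuning parameters, a resolution $\tau$ with $1/\tau\in\mathbb N$ and a threshold $\beta\in(0,1)$. Their values, and the constants $C_1,C_2$ below, are fixed in the Appendix. Put $\sigma=\beta\tau$. For $U\subseteq[n]$, let $\Theta_\tau(U)$ consist of those $\theta\in\Theta$ whose coefficients lie in $\tau\mathbb Z$ and vanish unless $S$ meets $U$.

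A *filter* consists of:

- disjoint sets $A,\Lambda\subseteq[n]$ with $|A|\le k-1$, whose union $U$ has at most $k^2d$ nodes;
- a configuration $u\in\mathcal X^U$ and numbers $t_i\in\sigma\mathbb Z\cap[0,1]$ for $i\in A$;
- a parameter $\vartheta\in\Theta_\tau(U)$.

It acts on signed measures by
$$\begin{aligned}(Tf)(x)&=e^{H_\vartheta(x)-H_\vartheta(x^u)}\sum_{y\in\mathcal X^U}\varphi(y)f(x^y),\\ \varphi(y)&=\mathbf 1\{y_\Lambda=u_\Lambda\}\prod_{i\in A}\big(\mathbf 1\{y_i=u_i\}-t_i\big).\end{aligned}\tag{4.1}$$
The factor $\varphi$ conditions on $\Lambda$ and cancels components at the anchors $A$. The exponential factor restores the nodes of $U$, with $\vartheta$ as a guess for the coefficients that involve them.

We use two statistics built from the scores (1.3). The first is
$$R(f;\theta)=\max\big|\langle f,\chi^\theta_{i,s}\,\psi\rangle\big|,$$
where the maximum is over $i$, $s$ and functions $|\psi|\le1$ of at most $L$ nodes other than $i$. The second is
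$$\mathcal S(f;\vartheta_1,\dots,\vartheta_k)=\max\Big|\Big\langle f,\ \psi\prod_{b=1}^k\chi^{\vartheta_b}_{i_b,s_b}\Big\rangle\Big|.$$
Here $i_1,\dots,i_k$ are distinct nodes, no two of which are adjacent in any $G_{\vartheta_b}$. The symbols $s_b$ are arbitrary, and $|\psi|\le1$ depends on at most $L$ nodes other than $i_1,\dots,i_k$. Once the nodes of $\psi$ are chosen, each maximum over $\psi$ is the $\ell_1$ norm of a table of bounded size.

**Algorithm 1.** Carry out Steps 1–3 for every filter.

1. Compute $Z=\langle T\hat p,1\rangle$. Discard the filter if $|Z|<\beta$. Otherwise put $\hat g=T\hat p/Z$.
2. For each node $i$, find
$$\theta^{(i)}\in\arg\max_{\theta\in\Theta_\tau(\{i\})}\ \sum_x\hat g(x)\log\pi_i^\theta(x_i\mid x).\tag{4.2}$$
Let $\hat\theta_{S,z}$ be $\theta^{(\min S)}_{S,z}$, soft-thresholded at level $C_1\tau$. Discard the filter if $\hat\theta\notin\Theta$.
3. If $R(\hat g;\hat\theta)\le C_2\tau$, add $(\hat\theta,\hat g)$ to a list $\mathcal L$.
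4. Choose $k$ members $(\hat\theta_b,\hat g_b)$ of $\mathcal L$, with repetition allowed, in one of two ways.
   - (a) To estimate the mixture, minimize $\|\hat p-\sum_b\hat w_b\hat g_b\|_{(L)}$ jointly over the members and over probability vectors $\hat w\in(\tau\mathbb Z)^k$.
   - (b) To estimate the components, minimize $\mathcal S(\hat p;\hat\theta_1,\dots,\hat\theta_k)$, and compute the weights by (B.3).

Only marginals of bounded order are ever computed. Indeed, $\langle Tf,\psi\rangle=\langle f,\psi'\rangle$ with
$$\psi'(x)=\varphi(x_U)\sum_{z\in\mathcal X^U}\psi(x^z)\,e^{H_\vartheta(x^z)-H_\vartheta(x^u)}.$$
This function is bounded by $C\|\psi\|_\infty$, and it depends on at most $(d+1)k^2d\le L$ nodes besides those of $\psi$. In particular,
$$\|Tf\|_{(2L)}\le C\|f\|_{(3L)}.\tag{4.3}$$

The empirical marginals of order $3L$ can be tabulated in time $CNn^{O(L)}$. There are at most $Cn^{(d+1)k^2d}\sigma^{-(k-1)}\tau^{-k^2d\nu}$ filters, and each is processed in time $Cn^{O(L)}\tau^{-\nu}$. Step 4 takes time $C|\mathcal L|^k\tau^{-k}n^{O(L)}$. With the tuning parameters of the Appendix, these counts give the stated running times. We count exponentials and logarithms as single operations.

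## 5. Conclusion

We have shown that mixtures of a fixed number of Markov random fields with bounded degrees and coefficients can be learned in polynomial time at every temperature, without nondegeneracy conditions. Conditioning and pseudo-likelihood scores suffice both to find the components and to validate them.

The exponents are large, and we make no claim of practical efficiency. Our proof conditions on entire neighborhoods, so it does not cover dense interaction matrices with bounded row sums. That case remains open. So does the question of whether, for pairwise fields, the exponent of $n$ can be made independent of $d$.

## Appendix A. Proof of Theorem 2.2

We begin with some elementary facts. An *increment* of a function $H$ at node $i$ is a difference $H(x^{i\to s})-H(x^{i\to s'})$, and $\mathrm{Lip}(H)$ is the largest absolute increment. Let $G$ be a graph of maximum degree at most $D$ on at most $n$ nodes. Call $H$, and the law $P\propto e^H$, *local* on $G$ if every increment at $i$ depends only on $x_{\partial i}$ and has absolute value at most $2\nu\lambda$.

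For $\theta\in\Theta$, the law $P_\theta$ is local on any such graph containing $G_\theta$. Fixing the values of some nodes preserves locality and does not increase $\mathrm{Lip}(H-H')$. Under a local law, a set of nodes is independent of the remaining nodes given its neighbors. Local laws $P,P'$ also have the following properties.

- **(F1)** Every single-node conditional probability is at least $\delta=e^{-2\nu\lambda}/q$. Hence each $z\in\mathcal X^W$ has probability at least $\delta^{|W|}$ given the other coordinates. For $|W|\le C$ and $X\sim P$, it follows that conditioning on $X_W=z$ changes the law of $X_{W^c}$ by at most a constant factor, and that the law of $X^z$ is at most $CP$ pointwise.
- **(F2)** For fixed $i$ and $x$, the largest difference between the conditional probabilities of $P$ and $P'$ is comparable, up to constants, to the largest increment of $H-H'$ there. This holds because increments are logarithms of ratios of conditional probabilities.
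- **(F3)** If $\mathrm{Lip}(H-H')\le t$, then $e^{-nt}\le P/P'\le e^{nt}$.
- **(F4)** For $\theta,\theta'\in\Theta$, the quantity $\Delta_i(\theta,\theta')$ is comparable to $\max_{S\ni i,z}|\theta_{S,z}-\theta'_{S,z}|$. Moreover, $\|P_\theta-P_{\theta'}\|_1\le Cn\|\theta-\theta'\|_\infty$.

To see (F4), note that an increment at $i$ involves at most $\nu$ coefficients of each parameter. Conversely, by Möbius inversion, a coefficient with $i\in S$ is an alternating sum of $2^{|S|-1}$ increments at $i$. Now apply (F2) and (F3).

Write $H_b,P_b,\pi_i^b$ for the objects associated with $\theta_b$. Let $G^*$ be the union of the $k$ true graphs, which has maximum degree at most $kd$. By Hoeffding's inequality and a union bound, the event
$$\mathcal E=\{\|\hat p-p\|_{(3L)}\le\sigma\}$$
has probability at least $1-\rho$ whenever
$$N\ge C\sigma^{-2}\log(n/\rho).\tag{A.1}$$
The rest of the argument is deterministic on $\mathcal E$.

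A *design* for component $a$ consists of an independent set $A$ of $G^*$, distinct labels $b_i\in[k]\setminus\{a\}$ for $i\in A$, and a configuration $u$ on $U=A\cup\Lambda$. Here $\Lambda$ is the set of $G^*$-neighbors of $A$, so $|U|\le(k-1)(kd+1)\le k^2d$. Put
$$\mu_i^b=\pi_i^b(u_i\mid u_\Lambda),\qquad \Gamma=\prod_{i\in A}|\mu_i^a-\mu_i^{b_i}|.$$
The components not among the $b_i$, including $a$, are the *survivors*. The design is *$\tau$-good* if every survivor $b$ satisfies
$$|\mu_i^b-\mu_i^a|\le|\mu_i^{b_i}-\mu_i^a|\qquad\text{for all }i\in A,\tag{A.2}$$
$$|\pi_j^b(s\mid x^u)-\pi_j^a(s\mid x^u)|\le\tau\qquad\text{for all }j\notin U\text{ and all }s,x.\tag{A.3}$$

**Lemma A.1** (Existence of a filter). *For every $a$ and $\tau\in(0,1)$, there is a $\tau$-good design for $a$ with $\Gamma\ge\tau^{k-1}$.*

**Lemma A.2** (Consistency of the filtered pseudo-likelihood). *There are constants $C_1,C_2,C_3\ge1$ with the following property. Suppose $\mathcal E$ holds, $\tau\le c$, and $a$ has a $\tau$-good design with $w_a\Gamma\ge C_3\beta$. Then some $(\hat\theta,\hat g)\in\mathcal L$ has $\|\hat\theta-\theta_a\|_\infty\le C\tau$.*

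**Lemma A.3** (Validation). *On $\mathcal E$, every $(\hat\theta,\hat g)\in\mathcal L$ satisfies $\|\hat g-P_{\hat\theta}\|_{(L)}\le Cn^{2k-1}\tau$.*

We first deduce the theorem. Take $1/\tau=\lceil C_4n^{4k-2}/\varepsilon\rceil$ for a large constant $C_4$, and $\beta=\tau^k/C_3$. The assumed sample size gives (A.1), so we may work on $\mathcal E$.

By Lemmas A.1 and A.2, each component with $w_a\ge\tau$ is within $C\tau$ of a member $(\hat\theta,\hat g)$ of $\mathcal L$. By Lemma A.3 and (F4), this member has $\|\hat g-P_a\|_{(L)}\le Cn^{2k-1}\tau$. Give the other components weight zero, and round the remaining weights to a probability vector in $(\tau\mathbb Z)^k$. This changes the weights by at most $C\tau$. Hence the minimum in Step 4(a) is at most $Cn^{2k-1}\tau$.

Applying Lemma A.3 to the members actually selected gives
$$\Big\|p-\sum_b\hat w_bP_{\hat\theta_b}\Big\|_{(L)}\le Cn^{2k-1}\tau .$$
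By Theorem 2.4, the total variation error is at most $Cn^{4k-2}\tau$. This is at most $\varepsilon$ when $C_4$ is large. $\square$

### A.1. Proof of Lemma A.1

Among the finitely many designs for $a$, choose one that maximizes $\Gamma\tau^{-|A|}$. The empty design has value $1$, so $\Gamma\ge\tau^{|A|}\ge\tau^{k-1}$. Conditions (A.2) and (A.3) are trivial for $b=a$, so let $b\ne a$ be a survivor.

If (A.2) fails at $i$, replacing the label $b_i$ by $b$ increases $\Gamma$. This contradicts maximality.

Suppose (A.3) fails at $j,s,x$. Since $j\notin U$, it is not adjacent to any anchor. Add $j$ to $A$ with label $b_j=b$ and symbol $u_j=s$, and extend $u$ to the neighbors of $j$ by the values of $x^u$. The old factors of $\Gamma$ are unchanged, and the new factor exceeds $\tau$. This again contradicts maximality. $\square$

### A.2. Proof of Lemma A.2

Consider the filter with the design's $A,\Lambda,u$ and with $|t_i-\mu_i^{b_i}|\le\sigma$. Let $\vartheta$ consist of the coefficients of $\theta_a$ that meet $U$, rounded toward zero to multiples of $\tau$. Let $T^\circ$ be the operator (4.1) with the exact values $\mu_i^{b_i}$ in place of $t_i$.

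*The filtered population.* Under each $P_b$, given $X_\Lambda=u_\Lambda$, the anchors are independent of one another and of $X_{U^c}$. The conditional law of $X_{U^c}$ is proportional to $e^{H_b(x^u)}$. Hence
$$T^\circ p=\sum_b\kappa_bQ_b,\qquad \kappa_b=\zeta_bw_b\prod_{i\in A}(\mu_i^b-\mu_i^{b_i}),$$
where $Q_b\propto e^{\tilde H_b}$ is the probability distribution with
$$\tilde H_b(x)=H_b(x^u)+H_\vartheta(x)-H_\vartheta(x^u).$$
The factors $\zeta_b$ lie in $[c,C]$, by (F1) and the boundedness of the exponent in (4.1).

If $b$ is not a survivor, then $\kappa_b=0$. If it is, (A.2) shows that $\mu_i^b-\mu_i^{b_i}$ is zero or has the sign of $\mu_i^a-\mu_i^{b_i}$. Thus all nonzero $\kappa_b$ have the same sign. Their sum $\kappa$ satisfies $|\kappa|\ge cw_a\Gamma\ge2\beta$ when $C_3$ is large, and $g^\circ=T^\circ p/\kappa$ is a convex combination of the surviving $Q_b$.

For a survivor $b$, write
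$$(\tilde H_b-H_a)(x)=(H_b-H_a)(x^u)+\big\{(H_\vartheta-H_a)(x)-(H_\vartheta-H_a)(x^u)\big\}.$$
The first term has zero increments in $U$. Its increments elsewhere are at most $C\tau$, by (A.3) and (F2). The term in braces involves only the boundedly many coefficients that meet $U$, so its absolute value is at most $C\tau$. Therefore all single-node conditional probabilities of $Q_b$ are within $C\tau$ of those of $P_a$. The conditionals $\pi_i^\circ$ of $g^\circ$ are pointwise convex combinations of those of the $Q_b$, so
$$|\pi_i^\circ(s\mid x)-\pi_i^a(s\mid x)|\le C\tau\qquad\text{for all }i,s,x.\tag{A.4}$$
In particular, $\pi_i^\circ\ge\delta/2$ for small $\tau$.

*The filtered sample.* By (4.3) and the choice of the $t_i$, we have $\|T\hat p-T^\circ p\|_{(2L)}\le C\sigma$. Thus $|Z-\kappa|\le C\beta\tau\le\beta$, and the filter passes Step 1. Since $Z(\hat g-g^\circ)=T\hat p-T^\circ p+(\kappa-Z)g^\circ$, we obtain
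$$\|\hat g-g^\circ\|_{(2L)}\le C\tau.\tag{A.5}$$

*The estimate.* Fix $i$. Let $\bar\theta\in\Theta_\tau(\{i\})$ be obtained by rounding toward zero the coefficients of $\theta_a$ that involve $i$. Let $\bar\pi$ and $\hat\pi$ be the conditionals at $i$ given by $\bar\theta$ and $\theta^{(i)}$. Put
$$\omega=\Delta_i(\bar\theta,\theta^{(i)}),\qquad h(x)=\log\frac{\bar\pi(x_i\mid x)}{\hat\pi(x_i\mid x)}.$$
The function $h$ depends on at most $2d+1$ nodes, and $|h|\le C\omega$. By (A.4) and (F4), $\bar\pi$ is within $C\tau$ of $\pi_i^\circ$. Optimality in (4.2) and (A.5) now give
$$\begin{aligned}0\ge\langle\hat g,h\rangle&\ge\langle g^\circ,h\rangle-C\tau\omega\\ &\ge\mathbb E_{g^\circ}\mathrm{KL}\big(\bar\pi(\cdot\mid X)\,\|\,\hat\pi(\cdot\mid X)\big)-C\tau\omega\ \ge\ c\omega^2-C\tau\omega .\end{aligned}$$
The last step uses Pinsker's inequality on a configuration of at most $2d$ nodes at which $\omega$ is attained. That configuration has $g^\circ$-probability at least $(\delta/2)^{2d}$.

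Hence $\omega\le C\tau$. By (F4), all coefficients of $\theta^{(i)}$ that involve $i$ are within $C_1\tau$ of those of $\theta_a$, for a suitable constant $C_1$. After soft-thresholding, $\|\hat\theta-\theta_a\|_\infty\le2C_1\tau$, and no coefficient of $\hat\theta$ exceeds the corresponding coefficient of $\theta_a$ in magnitude. Thus $\hat\theta\in\Theta$.

Finally, conditioning on all coordinates other than $i$ and using (A.4) and (F4) gives $R(g^\circ;\hat\theta)\le C\tau$. The test functions in $R$ depend on at most $2L$ nodes. By (A.5), the filter passes Step 3 for a suitable constant $C_2$. $\square$

### A.3. Proof of Lemma A.3

This proof uses the definitions and results of Appendix C. Fix a filter that reaches $\mathcal L$, and put $g=Tp/Z$. By (4.3), $\|\hat g-g\|_{(2L)}\le C\sigma/\beta=C\tau$. Therefore
$$R(g;\hat\theta)\le C\tau,\qquad|\langle g,1\rangle-1|\le C\tau.\tag{A.6}$$

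Work on $G=G^*\cup G_{\hat\theta}$, which has maximum degree at most $D$. Let $P_0=P_{\hat\theta}$ and $F=g/P_0$. Let $W$ consist of $U$ and its neighbors in $G^*\cup G_\vartheta$, so that $|W|\le k^2d(D+1)\le kD^2$. By (4.1), each ratio $TP_b/P_b$ depends only on $x_W$. Thus $g$ becomes a $k$-term sum once the coordinates in $W$ are fixed.

Fix $i$, $s$ and a configuration $z$ on $(W\cup\partial i)\setminus\{i\}$. Let $y$ denote the remaining coordinates other than $i$, and define
$$f(y)=\sum_{t\in\mathcal X}\big(\mathbf 1\{t=s\}-\pi_i^{\hat\theta}(s\mid z)\big)\,g(t,z,y).$$
Since $z$ fixes $\partial i$, the laws $P_b(y\mid t,z)$ do not depend on $t$. Hence $f$ is a $k$-term sum. Also $kD^2+D+(k-1)(D^2+1)\le L$, so
$$\|f\|_{((k-1)(D^2+1))}\le R(g;\hat\theta).$$
Lemma C.2 and (A.6) give $\|f\|_1\le Cn^{k-1}\tau$.

Let $\bar F_i$ be the $P_0$-conditional expectation of $F$ given all coordinates other than $i$. Then $f(y)=P_0(s,z,y)\,(F-\bar F_i)(s,z,y)$. Summing over $s$ and $z$ gives $\mathbb E_0|F-\bar F_i|\le Cn^{k-1}\tau$. Since $\bar F_i$ does not depend on $x_i$, (F1) yields
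$$\mathcal G(F)\le Cn^{k-1}\tau.$$

Now fix any $z\in\mathcal X^W$. Lemma C.3 applies to $F_z$ under $P_0(\cdot\mid z)$. Together with (C.1) and (F1), it gives
$$\mathcal V(F)\le C\mathcal G(F)+C\mathcal V_z(F_z)\le Cn^k\mathcal G(F)\le Cn^{2k-1}\tau.$$
Finally, $\|g-\langle g,1\rangle P_0\|_1=\mathbb E_0|F-\mathbb E_0F|\le2\mathcal V(F)$. The lemma follows from (A.6) and the bound on $\hat g-g$. $\square$

## Appendix B. Proof of Theorem 2.6

Take $\beta=w_0\gamma^{k-1}/C_3$ and $1/\tau=\lceil C_5/(\eta w_0\gamma^{3k-3})\rceil$ for a large constant $C_5$. The assumed sample size gives (A.1), and we work on $\mathcal E$.

We repeatedly use the following greedy selection. In a graph of maximum degree $D$, a ball of radius two has at most $D^2+1$ nodes. Given at most $2k-1$ sets of at least $L$ nodes each, we can therefore choose one node from each set so that all mutual distances are at least three. The first node may also be prescribed. The chosen nodes have disjoint closed neighborhoods.

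*A good tuple exists.* Fix $a$. For every $b\ne a$, choose in this way an anchor $i$ with $\Delta_i(\theta_a,\theta_b)\ge\gamma$, and choose $u$ on its closed neighborhood to attain $\Delta_i$. The only survivor is $a$, so the design is $\tau$-good, and $\Gamma\ge\gamma^{k-1}$. By Lemma A.2, the list contains parameters $\vartheta_1,\dots,\vartheta_k$ with $\|\vartheta_b-\theta_b\|_\infty\le C\tau$.

Consider a test function in $\mathcal S(p;\vartheta_1,\dots,\vartheta_k)$. Under $P_b$, its $b$-th score has conditional mean at most $C\tau$ in absolute value, given all coordinates other than $i_b$. The other factors are bounded by one and do not depend on $x_{i_b}$. Hence $\mathcal S(p;\vartheta_1,\dots,\vartheta_k)\le C\tau$. Replacing $p$ by $\hat p$ changes $\mathcal S$ by at most $\sigma$, so the selected tuple satisfies
$$\mathcal S(p;\hat\theta_1,\dots,\hat\theta_k)\le C\tau.\tag{B.1}$$

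*The selected tuple is accurate.* Let $G$ be the union of the $k$ true graphs and the $k$ selected graphs. Fix $a$, and let $\xi_1,\dots,\xi_{2k-1}$ list all the $\hat\theta_b$, followed by the $\theta_b$ with $b\ne a$. We claim that if $i_1,\dots,i_{2k-1}$ have mutual distances at least three in $G$, then
$$w_0\prod_{j=1}^{2k-1}\Delta_{i_j}(\theta_a,\xi_j)\le C\tau.\tag{B.2}$$

To prove this, let $\Lambda$ be the union of the neighborhoods $\partial i_j$. Choose symbols $s_j$ and a configuration $z$ on $\Lambda$ that attain all the maxima $\Delta_{i_j}(\theta_a,\xi_j)$. The function
$$\mathbf 1\{x_\Lambda=z\}\prod_{j=1}^{2k-1}\chi^{\xi_j}_{i_j,s_j}(x)$$
is one of the test functions in (B.1). Given $X_\Lambda=z$, its factors are independent under every true component. Its mean is therefore zero under $P_b$ for $b\ne a$. Under $P_a$, its mean has absolute value $P_a(X_\Lambda=z)\prod_j\Delta_{i_j}(\theta_a,\xi_j)$. Now (F1) gives (B.2).

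Suppose that every $\hat\theta_b$ had $\Delta_i(\theta_a,\hat\theta_b)\ge\gamma/2$ at $L$ or more nodes. Greedy selection and (B.2) would give $w_0(\gamma/2)^{2k-1}\le C\tau$. This is false for large $C_5$, because $3k-3\ge2k-1$. Hence there is an index $b(a)$ such that $\Delta_i(\theta_a,\hat\theta_{b(a)})\ge\gamma/2$ at fewer than $L$ nodes.

For $a'\ne a$, Assumption 2.5 and the triangle inequality give $\Delta_i(\theta_a,\hat\theta_{b(a')})\ge\gamma/2$ at more than $L$ nodes. Thus $b(\cdot)$ is injective, and we may relabel so that $b(a)=a$.

Now assign an arbitrary node $i$ to $\hat\theta_a$ in (B.2), and select the other $2k-2$ nodes greedily, each with $\Delta_{i_j}\ge\gamma/2$. By (F4),
$$\eta':=\max_a\|\hat\theta_a-\theta_a\|_\infty\le\frac{C\tau}{w_0\gamma^{2k-2}}\le\frac{C}{C_5}\,\eta\gamma^{k-1}.$$
In particular, $\eta'\le\eta$ for large $C_5$.

*The weights.* For large $C_5$, any two of the estimates have $\Delta_i\ge\gamma/2$ at $2L$ or more nodes. Fix $a$. For each $b\ne a$, select such a node $i_b$ for the pair $\hat\theta_a,\hat\theta_b$, at mutual distances at least three in the union of the estimated graphs. Let $\Lambda$ be the set of their neighbors in that graph, and let $U=\Lambda\cup\{i_b:b\ne a\}$. Choose symbols $s_b$ and $z\in\mathcal X^\Lambda$ that attain the maxima $\Delta_{i_b}(\hat\theta_a,\hat\theta_b)$. Define
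$$\hat w_a=\langle\hat p,\phi_a\rangle,\qquad \phi_a(x)=\frac{\mathbf 1\{x_\Lambda=z\}}{P_{\hat\theta_a}(X_\Lambda=z\mid x_{U^c})}\prod_{b\ne a}\frac{\chi^{\hat\theta_b}_{i_b,s_b}(x)}{\pi_{i_b}^{\hat\theta_a}(s_b\mid z)-\pi_{i_b}^{\hat\theta_b}(s_b\mid z)}.\tag{B.3}$$

The function $\phi_a$ depends on at most $L$ nodes and is bounded by $C\gamma^{-(k-1)}$. Under $P_{\hat\theta_b}$, its conditional mean given $X_{U^c}$ is $\mathbf 1\{a=b\}$. Only boundedly many coefficients meet $U$, so the conditional laws of $X_U$ under $\hat\theta_b$ and $\theta_b$ differ by at most $C\eta'$ in $\ell_1$. Therefore
$$|\hat w_a-w_a|\le C\gamma^{-(k-1)}(\eta'+\sigma)\le\eta$$
for large $C_5$. $\square$

## Appendix C. Proofs of Technical Lemmas

In this appendix, $P_0,\dots,P_m$ are arbitrary local laws on a common graph, with $m\le2k$ and $P_b\propto e^{H_b}$. An *$m$-term sum* is a signed measure $f=\sum_{b=1}^m\alpha_bP_b$ with arbitrary real coefficients. None of the bounds below depends on the size of the $\alpha_b$. This matters in Lemma A.3, because an incorrect filter can make them very large.

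The inductions remove nodes from the graph, while $n$ remains a fixed upper bound on their number. Appendix C.1 treats nearly equal components, Appendix C.2 proves Theorem 2.4, and Appendix C.3 proves a Poincaré inequality for $m$-term sums.

### C.1. Sums of Nearly Equal Fields

**Lemma C.1.** *Suppose $m\ge1$ and $\mathrm{Lip}(H_b-H_{b'})\le2/n$ for all $0\le b,b'\le m$. Then*
$$\max_x|f(x)/P_0(x)|\le Cn^{m-1}\|f\|_{((m-1)(D+1))}.$$

*Proof.* By (F3), it suffices to bound $F=f/P_m$. The mean of $F$ under $P_m$ is $\langle f,1\rangle$, so
$$\max|F|\le|\langle f,1\rangle|+n\,\mathrm{Lip}(F).$$
If $m=1$, then $F$ is constant and the claim follows.

For $m>1$, fix $i,s,s'$ and a configuration $z$ on $\partial i$. Let $y$ denote the coordinates outside $\{i\}\cup\partial i$, and put
$$f'(y)=\frac{f(s,z,y)}{\pi_i^m(s\mid z)}-\frac{f(s',z,y)}{\pi_i^m(s'\mid z)}.$$
For every $b$ we have $P_b(s,z,y)=P_b(z)\,\pi_i^b(s\mid z)\,P_b(y\mid z)$. Hence the $m$-th component cancels, $f'$ is an $(m-1)$-term sum, and
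$$F(s,z,y)-F(s',z,y)=\frac{f'(y)}{P_m(z)\,P_m(y\mid z)}.$$
By (F1), $P_m(z)\ge c$ and $\|f'\|_{(j)}\le C\|f\|_{(j+D+1)}$. The induction hypothesis, with reference law $P_m(\cdot\mid z)$, gives $\mathrm{Lip}(F)\le Cn^{m-2}\|f\|_{((m-1)(D+1))}$. $\square$

### C.2. Proof of Theorem 2.4

The difference $p-p'$ is a $2k$-term sum on the union of the $2k$ graphs, which has maximum degree at most $D$. The theorem therefore follows from the next lemma.

**Lemma C.2.** *Every $m$-term sum with $m\ge1$ satisfies $\|f\|_1\le Cn^{m-1}\|f\|_{((m-1)(D^2+1))}$.*

*Proof.* We induct on $m$. If $\mathrm{Lip}(H_b-H_{b'})\le2/n$ for all $1\le b,b'\le m$, apply Lemma C.1 with $P_0=P_1$. This includes the case $m=1$.

Otherwise, we may assume that $H_1-H_2$ has an increment larger than $2/n$ in absolute value at some node $i$. Let $B=\{i\}\cup\partial i$, and fix any configuration $z$ on the nodes at distance exactly two from $i$. Under each $P_b$, given $z$, the block $X_B$ is independent of the remaining coordinates $y$. Let $v_b$ be its conditional law.

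The large increment depends only on $x_B$, so it is also an increment of $\log(v_1/v_2)$. Some $u\in\mathcal X^B$ therefore has $|\log(v_1(u)/v_2(u))|>1/n$. By (F1), $|v_1(u)-v_2(u)|\ge c/n$. The function
$$\psi(x_B)=\frac{\mathbf 1\{x_B=u\}-v_2(u)}{v_1(u)-v_2(u)}$$
is bounded by $Cn$, has mean one under $v_1$, and has mean zero under $v_2$.

For any $u'\in\mathcal X^B$, write
$$\mathbf 1\{x_B=u'\}=\big(\mathbf 1\{x_B=u'\}-v_1(u')\psi(x_B)\big)+v_1(u')\psi(x_B).$$
The first summand has mean zero under $v_1$, and the second has mean zero under $v_2$. Multiplying by $f(x_B,z,y)$ and summing over $x_B$ gives $f(u',z,\cdot)=f_1+f_2$. Each $f_\ell$ is an $(m-1)$-term sum with
$$\|f_\ell\|_{(j)}\le Cn\|f\|_{(j+D^2+1)}.$$
Apply the induction hypothesis to $f_1$ and $f_2$, and sum over the boundedly many pairs $(u',z)$. $\square$

### C.3. A Poincaré Inequality for Sums of Few Fields

Let $\mathbb E_0$ denote expectation for $X\sim P_0$, and define
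$$\mathcal V(F)=\min_{\kappa\in\mathbb R}\mathbb E_0|F(X)-\kappa|,\qquad\mathcal G(F)=\max_{i,s}\mathbb E_0|F(X^{i\to s})-F(X)|.$$
For $z\in\mathcal X^W$ with $|W|\le C$, put $F_z(y)=F(z,y)$. Let $\mathcal V_z$ and $\mathcal G_z$ be the same functionals under $P_0(\cdot\mid z)$. Then
$$\mathbb E_0|F(X)-F_z(X_{W^c})|\le C\mathcal G(F),\qquad\mathcal G_z(F_z)\le C\mathcal G(F).\tag{C.1}$$
For the first bound, overwrite the coordinates in $W$ one at a time. By (F1), each intermediate configuration has law at most $CP_0$. The second bound follows from $P_0(z)\ge c$.

At low temperature, $\mathcal V(F)/\mathcal G(F)$ can be exponentially large for a general function $F$. This cannot happen for the ratio of an $m$-term sum to $P_0$.

**Lemma C.3.** *If $f$ is an $m$-term sum and $F=f/P_0$, then $\mathcal V(F)\le Cn^m\mathcal G(F)$.*

*Proof.* We induct on $m$. If $m=0$, then $F=0$. For $m\ge1$ there are two cases.

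*Case 1: $\mathrm{Lip}(H_b-H_0)\le1/n$ for all $b$.* Fix $i,s,s'$ and a configuration $z$ on $\partial i$. By the factorization used in Lemma C.1,
$$F(s,z,y)-F(s',z,y)=\frac{f'(y)}{P_0(y\mid z)}$$
for an $m$-term sum $f'$. Restricting the expectation in $\mathcal G(F)$ to the event $\{X_i=s',X_{\partial i}=z\}$ shows that $\|f'\|_1\le C\mathcal G(F)$. Lemma C.1 now gives $\mathrm{Lip}(F)\le Cn^{m-1}\mathcal G(F)$. The claim follows because $\mathcal V(F)\le n\,\mathrm{Lip}(F)$.

*Case 2: $\mathrm{Lip}(H_b-H_0)>1/n$ for some $b$.* Assume $b=m$. By (F2), there are $i$, $s$ and $z\in\mathcal X^{\partial i}$ with $|\pi_i^0(s\mid z)-\pi_i^m(s\mid z)|\ge c/n$. Define
$$\psi(t)=\frac{\mathbf 1\{t=s\}-\pi_i^m(s\mid z)}{\pi_i^0(s\mid z)-\pi_i^m(s\mid z)},\qquad F'(y)=\sum_{t\in\mathcal X}\psi(t)\,\pi_i^0(t\mid z)\,F(t,z,y).$$
Then
$$F'(y)\,P_0(y\mid z)=\frac1{P_0(z)}\sum_t\psi(t)f(t,z,y).$$
This is an $(m-1)$-term sum, because $\psi$ has mean zero under $\pi_i^m(\cdot\mid z)$.

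Let $Y$ denote the coordinates of $X$ outside $\{i\}\cup\partial i$. Let $\mathcal V'$ and $\mathcal G'$ be the functionals under $P_0(y\mid z)$, which equals $P_0(y\mid t,z)$ for every $t$. The coefficients $\psi(t)\pi_i^0(t\mid z)$ sum to one and are bounded by $Cn$. Hence (C.1) gives
$$\mathbb E_0|F(X)-F'(Y)|\le Cn\,\mathcal G(F),\qquad\mathcal G'(F')\le Cn\,\mathcal G(F).$$
By (F1) and the induction hypothesis,
$$\mathcal V(F)\le Cn\,\mathcal G(F)+C\mathcal V'(F')\le Cn\,\mathcal G(F)+Cn^{m-1}\mathcal G'(F')\le Cn^m\mathcal G(F).\qquad\square$$
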